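\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{fact}[prop]{Fact}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\pp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Effective nonvanishing in anticyclotomic towers}
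\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $\lambda$-invariant of the Bertolini--Darmon anticyclotomic $p$-adic $L$-function of an ordinary weight-two newform by an explicit power of the level times the discriminant. This makes Vatsal's theorem on the $\mu$-invariant effective. We also bound the first layer of the anticyclotomic tower at which a Heegner point has infinite order, which gives an effective form of Mazur's conjecture. The proofs replace Ratner's theorem by an argument in characteristic $p$ on the Bruhat--Tits tree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be an imaginary quadratic field of discriminant $-D$ and class number $h_K$, let $p\nmid D$ be an odd prime, and let $K_\infty$ be the anticyclotomic $\Z_p$-extension of $K$. Put
$$w=(p+1)h_K.$$
This paper proves the following two theorems. The $p$-adic $L$-function and the Heegner points are recalled in section~\ref{sec:app}.

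\begin{thmA}[Effective form of Vatsal's theorem]\label{thmA}
Let $g$ be a weight-two newform on $\Gamma_0(N)$, with $N$ prime to $pD$, that is ordinary and residually irreducible at a prime $\pp\mid p$. Suppose that the part $N^-$ of $N$ supported on primes inert in $K$ is squarefree with an odd number of prime factors. Then the anticyclotomic $p$-adic $L$-function $L_p(g/K)$ has $\mu=0$ and
$$\lambda\le (ND)^{w^{4w}}.$$
If $g$ has rational coefficients, then $L(g/K,\xi,1)\ne0$ for every finite-order character $\xi$ of $\Gal(K_\infty/K)$ whose order exceeds this bound.
\end{thmA}

\begin{thmA}[Effective form of Mazur's conjecture]\label{thmB}
Let $E/\Q$ be an optimal elliptic curve of conductor $N$, with good ordinary reduction at $p$ and with $E[p]$ irreducible. Suppose that every prime factor of $N$ splits in $K$. Let $z_n\in E(K_\infty)$ be the trace of the Heegner point of conductor $p^n$. Then there is an $n$ with
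$$p^n\le (ND)^{C_0w^{6w}}$$
such that $z_n$ has infinite order and $z_n\notin pE(K_\infty)$. Here $C_0$ is an effectively computable absolute constant.
\end{thmA}

Both theorems come down to showing that a sum $f_1+\dots+f_k$ of mod-$p$ harmonic functions on the tree of $\mathrm{PGL}_2(\Q_p)$ cannot vanish to great depth, when the $f_i$ are invariant under pairwise incommensurable lattices. If it did, the pigeonhole principle would give two edges below which all the $f_i$ look alike. At the first generation where the comparison fails, each $f_i$ is translated by some $\tau_i\in\F_p$. In characteristic $p$ this yields a new relation $\sum\tau_if_i=0$ among \emph{the same functions}, with fewer terms. A counting argument lets us repeat the step until one term is left.

\medskip\noindent{\bf Earlier work:}
Mazur's conjecture \cite{Mazur} was proved by Cornut \cite{Cornut} and Vatsal \cite{V2}, following Vatsal's discovery \cite{V1} that Ratner's theorem \cite{Ratner} controls CM points of $p$-power conductor. The equality $\mu=0$ in Theorem~\ref{thmA} is also Vatsal's \cite{V2}. These results and their extensions \cite{CV,CH,Zhang} are qualitative. So are Cornut's second proof of Mazur's conjecture, through a case of the Andr\'e--Oort conjecture \cite{Cornut2}, and Shah's direct proof of the required case of Ratner's theorem \cite{Shah}. Lindenstrauss, Mohammadi and Yang \cite{LMY} have recently sketched a proof of effective equidistribution for unipotent orbits in $S$-arithmetic quotients of forms of $\mathrm{SL}_2^n$. We do not use it, and we know of no earlier explicit bound for $\lambda(L_p(g/K))$. For Kubota--Leopoldt $p$-adic $L$-functions, by contrast, the proofs of $\mu=0$ by Ferrero--Washington \cite{FW} and Sinnott \cite{Sinnott} lead to bounds for $\lambda$ that are polynomial in the conductor for fixed $p$; see \cite{Angles}.

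Several ingredients are borrowed. The separation of the genus subgroup in section~\ref{sec:lattices}, and the passage from Heegner points to a definite quaternion algebra, are due to Vatsal and Cornut. Comparing nearby points is the basic device in the work of Margulis and Ratner. Section~\ref{sec:small} uses a contraction inequality of the kind introduced in \cite{EMM}, applied to pairs of points as in \cite{BQ,BH}. The new step is Lemma~\ref{shorten}.

\medskip\noindent{\bf Plan of the paper:}
After the preliminaries, section~\ref{sec:ent} states the general result, Theorem~\ref{ent}. Section~\ref{sec:toy} explains how a relation is shortened. Section~\ref{sec:app} deduces Theorems~\ref{thmA} and~\ref{thmB}. Sections~\ref{sec:begin} and~\ref{sec:small} prove an independence theorem on the tree, and sections~\ref{sec:lattices} and~\ref{sec:dioph} verify its hypotheses for Gross points.

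\section{Preliminaries}

Throughout, $\F$ is a field of characteristic $p$.

\subsection{The tree and the depth}
The group $G=\mathrm{PGL}_2(\Q_p)$ acts on the tree whose vertices are the homothety classes of lattices in a two-dimensional $\Q_p$-vector space. All edges are oriented. The edge $e=(u\to v)$ has \emph{head} $v$, and its \emph{successors} are the $p$ edges $(v\to v')$ with $v'\ne u$. Put $\Sigma_0(e)=\{e\}$, and let $\Sigma_{n+1}(e)$ be the set of successors of edges in $\Sigma_n(e)$. The \emph{density} of a set in $\Sigma_n(e)$ is the proportion of these $p^n$ edges that it contains.

For a vertex $v=[\LL]$ and $m\ge1$, let $G_v(m)$ be the image in $G$ of $1+p^m\End(\LL)$. It is normal of index at most $p^{3m}$ in the stabilizer of $v$, and it fixes all vertices within distance $m$ of $v$. The \emph{depth} $\dep_v(\gamma)$ of $\gamma\in G$ is the largest $m$ with $\gamma\in G_v(m)$. It is $0$ if there is no such $m$, and $\infty$ if $\gamma=1$. We write $\dep_e$ for the depth at the head of $e$.

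\begin{lemma}\label{drift}
Let $\gamma\ne1$, let $d=\dep_e(\gamma)$, and put $\rho=2\sqrt2/3$. If $d=0$, then $\gamma$ has depth at most $1$ at each successor of $e$. If $d\ge1$, then
$$\frac1p\sum_{e'\in\Sigma_1(e)}2^{\dep_{e'}(\gamma)/2}\le\rho\,2^{d/2}.$$
\end{lemma}

\begin{proof}
Suppose $\gamma$ has depth $d\ge1$ at $v=[\LL]$. Represent it by $1+p^dY$, with $Y\in\End(\LL)$ nonscalar modulo $p$. Any neighbor $v'$ of $v$ is $[\Z_pl_1+p\Z_pl_2]$ for some basis $l_1,l_2$ of $\LL$. If $Y=(y_{ij})$ in that basis, then
$$\dep_{v'}(\gamma)=d+\min\{v_p(y_{11}-y_{22}),\ v_p(y_{12})+1,\ v_p(y_{21})-1\}.$$
This is $d-1$ unless $l_1$ is an eigenvector of $Y$ modulo $p$, which happens for at most two neighbors. If it exceeds $d$, then $y_{11}\equiv y_{22}$ and $y_{12}$ is a unit. In that case it equals $d+1$, and $Y$ has only one eigenline modulo $p$. So the average is at most $2^{d/2}$ times
$$\frac1p\max\Big\{\sqrt2+\frac{p-1}{\sqrt2},\ 2+\frac{p-2}{\sqrt2}\Big\}=\frac{p+1}{p\sqrt2}\le\rho.$$
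The formula also shows that all neighbors of a vertex of depth at least $2$ have positive depth, which gives the first assertion.
\end{proof}

\subsection{Harmonic functions}
Let $a\in\F^\times$. An $\F$-valued function $f$ on edges is \emph{$a$-harmonic} if
$$\sum_{e'\in\Sigma_1(e)}f(e')=af(e)\qquad\text{for all }e.$$
Such a function, if it vanishes on $\Sigma_n(e)$, vanishes on $\Sigma_m(e)$ for all $m\le n$. We use this without comment.

\subsection{Gross points}\label{gross}
A hat denotes tensor product with $\wh\Z$, and a superscript $(p)$ omits the component at $p$. Write $\OO=\OO_K$ and $\OO_p=\OO\otimes\Z_p$. Let $N=N^+N^-$ be prime to $pD$. Let $B$ be a definite quaternion algebra over $\Q$ of discriminant $N^-$ containing $K$, and let $R\subset B$ be an Eichler order of level $N^+$ containing $\OO$. Put
$$X=B^\times\backslash\wh B^\times/\wh R^\times.$$
We identify $R_p$ with $\End_{\Z_p}(\OO_p)$, with $\OO_p$ acting by multiplication. The vertices of the tree are then the elements of $B_p^\times/\Q_p^\times R_p^\times$. Since $\wh\Q^\times=\Q^\times\wh\Z^\times$ acts trivially on $X$, an element $x\in\wh B^{(p)\times}$ and a vertex $v$ determine a point $(x,v)\in X$. The Hecke operator $T_p$ sums a function over the neighbors of $v$.

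Put $v_n=[\Z_p+p^n\OO_p]$ and $e_n=(v_{n-1}\to v_n)$. The heads of the edges in $\Sigma_n(e_1)$ are the classes of the lattices $\Z_py+p^{n+1}\OO_p$ with $y\in1+p\OO_p$. Hence
\begin{equation}\label{orbit}
\Sigma_n(e_1)=(1+p\OO_p)\,e_{n+1}.
\end{equation}

The Galois group over $K$ of the union $K[p^\infty]$ of the ring class fields of $p$-power conductor is
$$\GG=\wh K^\times/K^\times\wh\Q^\times\wh\OO^{(p)\times}.$$
For $n\ge1$ let $\GG_n$ be the image of $1+p^n\OO_p$. Then $\GG/\GG_n=\Pic(\Z+p^n\OO)$, and $\GG_1\cong\Z_p$ has index at most $w$. So the torsion subgroup $\Delta\subset\GG$ meets $\GG_1$ trivially and has order at most $w$. The quotient $\GG/\Delta$ is $\Gal(K_\infty/K)$.

For an idele $\sigma=(x,y)$, with $y$ its component at $p$, put $\sigma\cdot v=(x,yv)\in X$. This depends only on the class of $\sigma$ in $\GG$. The points $\sigma\cdot v_n$ are \emph{Gross points} of conductor $p^n$.

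\section{The Effective Nonvanishing Theorem}\label{sec:ent}

\subsection{Statement}
\begin{thm}[Effective Nonvanishing Theorem]\label{ent}
In the setting of subsection~\ref{gross}, let $\varphi:X\to\F$ be a nonconstant function with $T_p\varphi=a\varphi$ and $a\ne0$. Let $\chi:\Delta\to\F^\times$ be a character. Then there are $n\ge1$ and $\sigma\in\GG_1$ such that
$$2wp^{n+1}\le(ND)^{w^{4w}}\qquad\text{and}\qquad
\sum_{\delta\in\Delta}\chi(\delta)\big(a\varphi(\delta\sigma\cdot v_{n+1})-\varphi(\delta\sigma\cdot v_n)\big)\ne0.$$
\end{thm}

\subsection{Discussion}
\begin{enumerate}
\item {\bf Constants must be excluded.} If $\varphi$ is a nonzero constant, then $a=1$ and every term vanishes. We need no hypothesis on the other Hecke operators.
\item {\bf The size of the bound.} For fixed $K$ and $p$ it is polynomial in $N$. We have not tried to optimize the exponent, and do not expect it to be near the truth.
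\item {\bf The role of the characteristic.} Lemma~\ref{shorten} uses that $\F$ has characteristic $p$ and that $a\neq0$. We do not treat supersingular primes, or Vatsal's nonvanishing theorem modulo primes different from $p$.
\end{enumerate}

\section{A toy case, and how to shorten a relation}\label{sec:toy}

Suppose that one $a$-harmonic function $f$ is invariant under two subgroups of $G$. Suppose also that a product of elements of these subgroups fixes an edge $e$ and permutes its successors cyclically. Then $f$ is constant on the successors, so $af(e)$ is a multiple of $p$ and $f(e)=0$. A two-term relation has become a one-term relation. The next lemma does this for any number of terms.

\begin{lemma}\label{shorten}
For $i$ in a finite set $I$, let $f_i$ be an $a$-harmonic function invariant under $\gamma_i\in G$, and let $c_i\in\F_p$. Suppose that every $\gamma_i$ sends the edge $e$ to the same edge $e'$. Fix $i_0\in I$, and suppose that
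$$r=\min_{i\in I}\dep_e(\gamma_i^{-1}\gamma_{i_0})$$
is positive and finite. If $\sum c_if_i$ vanishes on $\Sigma_{r+1}(e)$ and on $\Sigma_{r+1}(e')$, then there are a successor $e^+$ of $e$ and a nonzero $\tau\in\F_p^I$, with $\tau_{i_0}=0$, such that $\sum\tau_ic_if_i$ vanishes on $\Sigma_{r-1}(e^+)$.
\end{lemma}

\begin{proof}
Choose coordinates in which $e=([\Z_p\oplus p\Z_p]\to[\Z_p^2])$. Identify $s\in\Z/p^j\Z$ with the edge of $\Sigma_j(e)$ whose head is $[\Z_p(s,1)+p^j\Z_p^2]$. Represent $\kappa_i=\gamma_i^{-1}\gamma_{i_0}$ by $1+p^rY_i$, with $Y_i$ integral and $Y_{i_0}=0$. If $Y_i$ has entries $y_{11},y_{12},y_{21},y_{22}$, then $\kappa_i$ acts on $\Z/p^{r+1}\Z$ by
$$s\mapsto s+p^rP_i(s),\qquad P_i(s)=y_{12}+(y_{11}-y_{22})s-y_{21}s^2\in\F_p[s].$$
Some $Y_i$ is nonscalar modulo $p$, so some $P_i$ is nonzero. As $p\ge3$, there is an $s_0\in\F_p$ for which $\tau=(P_i(s_0))_i$ is nonzero. Let $e^+$ be the successor of $e$ labeled $s_0$.

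Fix an integer $s\equiv s_0\pmod p$, and for $x\in\F_p$ put $F_i(x)=f_i(s+p^rx\bmod p^{r+1})$. Since $f_i\circ\gamma_{i_0}=f_i\circ\kappa_i$, the two hypotheses give
$$\sum_ic_iF_i(x)=0,\qquad\sum_ic_iF_i(x+\tau_i)=0\qquad(x\in\F_p).$$
Multiply the difference by $x$ and sum over $x$. This makes sense because $\F_p\subset\F$, and it gives
$$0=\sum_ic_i\sum_{x\in\F_p}\big(x-(x-\tau_i)\big)F_i(x)=a\sum_i\tau_ic_if_i(s\bmod p^r).$$
The classes $s\bmod p^r$ run through $\Sigma_{r-1}(e^+)$.
\end{proof}

\section{Applications to $\lambda$-invariants and Heegner points}\label{sec:app}

\subsection{Proof of Theorem~\ref{thmA}}
The hypotheses provide $B$ and $R$ as in subsection~\ref{gross}. Let $\OO_g$ be the completion at $\pp$ of the ring of integers of the Hecke field. Let $\varphi:X\to\OO_g$ be the Jacquet--Langlands transfer of $g$, scaled to be nonzero modulo $\pp$. Let $\alpha$ be the unit root of $x^2-a_p(g)x+p$. The formula
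$$\nu(\sigma\GG_n)=\alpha^{-n}\big(\alpha\varphi(\sigma\cdot v_n)-\varphi(\sigma\cdot v_{n-1})\big)\qquad(n\ge1)$$
defines a measure on $\GG$. Let $\theta$ be its image in $\OO_g[[\GG/\Delta]]\cong\OO_g[[T]]$. By definition $L_p(g/K)=\theta\theta^*$, where $*$ inverts group elements \cite{BD}. For a ramified finite-order character $\xi$ of $\GG/\Delta$, the number $\xi(\theta)^2$ is a nonzero multiple of $L(g/K,\xi,1)$ \cite[Theorem A]{CH}.

The reduction of $\varphi$ is nonconstant. Otherwise $a_q(g)\equiv q+1$ for all primes $q\nmid N$, contrary to residual irreducibility. Apply Theorem~\ref{ent} to this reduction, with $\chi=1$. Since $\alpha\equiv a_p(g)$, we find that $\nu(\sigma\Delta\GG_{n+1})$ is a unit. The index of $\Delta\GG_{n+1}$ in $\GG$ is a power $p^j\le wp^n$. So $\theta$ has nonzero image in
$$(\OO_g/\pp)[T]/\big((1+T)^{p^j}-1\big)=(\OO_g/\pp)[T]/(T^{p^j}).$$
Thus $\mu(\theta)=0$ and $\lambda(L_p(g/K))=2\lambda(\theta)<2wp^n$, as required.

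Suppose that $\OO_g=\Z_p$ and that $\xi(\theta)=0$ for some $\xi$ of order $p^m>1$. Then $(p-1)p^{m-1}\le\lambda(\theta)$ by Weierstrass preparation, so $p^m\le2\lambda(\theta)$. Characters of order greater than $h_K$ are ramified, and the last assertion follows. \qed

\subsection{Proof of Theorem~\ref{thmB}}
Fix an ideal $\mathfrak n$ with $\OO/\mathfrak n\cong\Z/N\Z$. Let $P_n\in X_0(N)(K[p^\infty])$ be the Heegner point given by the order $\Z+p^n\OO$ and its intersection with $\mathfrak n$. Let $\pi:X_0(N)\to E$ be the optimal parametrization, with $\pi(\infty)=0$. Then $z_n=\sum_{\delta\in\Delta}\pi(P_n)^\delta$.

A prime $\ell\nmid6Np$ that is inert in $K$ splits completely in $K[p^\infty]/K$. We use two known facts about reduction at a place above such an $\ell$.

\begin{fact}[Deuring's theory; see \cite{BD,Cornut}]\label{deuring}
There are $B$ and $R$ as in subsection~\ref{gross}, of discriminant $\ell$ and level $N$, and a $T_p$-equivariant bijection from $X$ to the set of supersingular points of $X_0(N)(\F_{\ell^2})$. With a suitable normalization of the reciprocity map, it sends $\sigma\cdot v_n$ to the reduction of $P_n^\sigma$ for all $n$ and $\sigma$.
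\end{fact}

\begin{fact}[Ihara \cite{Ihara}; see \cite{Prasad}]\label{ihara}
The quotient of $J_0(N)(\F_{\ell^2})$ by the subgroup generated by differences of supersingular points is killed by $T_q-q-1$ for all primes $q\nmid N\ell$.
\end{fact}

Let $K'=K(E[p],\sqrt{-1},\sqrt m)$, where $m$ is the product of the primes dividing $6N$. This Galois extension of $\Q$ has degree at most $8p^4$ and is ramified exactly at the primes dividing $6NDp$. The discriminant bound in \cite[\S1]{Serre} gives $\log|d_{K'}|\ll p^5\log(ND)$. By \cite{LMO}, every conjugacy class of $\Gal(K'/\Q)$ is the Frobenius class of an unramified prime $\ell$ with $\log\ell\ll\log|d_{K'}|$. Both implied constants are absolute and effective. Choose such an $\ell$ for the class of complex conjugation. Then $\ell\nmid6NDp$ is inert in $K$, and $V=E(\F_{\ell^2})/pE(\F_{\ell^2})$ is nonzero.

The kernel of $J_0(N)\to E$ is connected, so $J_0(N)[p]\to E[p]$ is onto. Taking Frobenius coinvariants shows that $J_0(N)(\F_{\ell^2})\to V$ is onto. Since $E[p]$ is irreducible, $a_q(E)\not\equiv q+1\pmod p$ for some $q\nmid N\ell$. By Fact~\ref{ihara}, the differences of supersingular points therefore generate $V$. Composing $\pi$ with a suitable linear form on $V$ gives a nonconstant function $\varphi:X\to\F_p$ with $T_p\varphi=a_p(E)\varphi$.

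Apply Theorem~\ref{ent} at level $N\ell$, with $\chi=1$. By Fact~\ref{deuring}, one of $z_n^\sigma$ and $z_{n+1}^\sigma$ has nonzero image in $V$. So one of $z_n$ and $z_{n+1}$ lies outside $pE(K_\infty)$, and
$$p^{n+1}\le(N\ell D)^{w^{4w}}\le(ND)^{C_0w^{6w}}.$$
Finally, $E(K)[p]$ is stable under $\Gal(\overline\Q/\Q)$, and it is not all of $E[p]$ because $\mu_p\not\subset K$. Hence it is zero. Since $K_\infty/K$ is pro-$p$, also $E(K_\infty)[p]=0$. Every torsion point of $E(K_\infty)$ thus lies in $pE(K_\infty)$, so our point has infinite order. \qed

\section{The proof of Theorem~\ref{ent} begins}\label{sec:begin}

\subsection{An independence theorem on the tree}
We will deduce Theorem~\ref{ent} from the following statement. Fix an edge $e_*$ and write $\Sigma_t=\Sigma_t(e_*)$.

\begin{thm}\label{tree}
Let $\Gamma_1,\dots,\Gamma_k$ be subgroups of $G$, and let $f_i$ be a $\Gamma_i$-invariant $a$-harmonic function for each $i$. Suppose that integers $A,H\ge1$ satisfy the following conditions.
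\begin{enumerate}
\item\label{H1} Each $\Gamma_i$ acts freely on the vertices, with at most $2^H$ orbits.
\item\label{H2} No $f_i$ vanishes identically on $\Sigma_H(e)$, for any edge $e$.
\item\label{H3} If $i\ne j$, if $1\ne\gamma\in\Gamma_i$, and if $e$ and $\gamma e$ both lie in $\Sigma_t$, then
$$\dep_e(\gamma^{-1}\gamma')\le A(t+H)\qquad\text{for all }\gamma'\in\Gamma_j.$$
\end{enumerate}
Then $f_1+\dots+f_k$ does not vanish identically on $\Sigma_n$, where $n=36AH(22k^2p)^{k-1}$.
\end{thm}

\subsection{Equivalent edges}
To apply Lemma~\ref{shorten} we need pairs of edges that look alike to a given depth, but not to a much greater one.

\begin{defn}
Let $I\subset\{1,\dots,k\}$ and $m\ge1$. Edges $e,e'$ are \emph{$(I,m)$-equivalent} if there are $\gamma_i\in\Gamma_i$ with $\gamma_ie=e'$ and $\dep_e(\gamma_i^{-1}\gamma_j)\ge m$ for all $i,j\in I$.
\end{defn}

This is an equivalence relation, because $\gamma G_v(m)\gamma^{-1}=G_{\gamma v}(m)$. The next two results say that there are few classes when $m$ is small, and that each class is small when $m$ is large.

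\begin{lemma}\label{few}
There are at most $(2^Hp^{3m})^k$ classes for $(I,m)$-equivalence.
\end{lemma}

\begin{proof}
Let $v$ be the head of $e_*$. Write each edge as $xe_*$ with $x\in G$, and record the double cosets $\Gamma_ixG_v(m)$ for $i\in I$. By (\ref{H1}), there are at most $2^Hp^{3m}$ choices for each. If $x$ and $x'$ have the same record, then $x'=\gamma_ix\kappa_i$ with $\gamma_i\in\Gamma_i$ and $\kappa_i\in G_v(m)$. So $\gamma_ixe_*=x'e_*$, and $\gamma_i^{-1}\gamma_j=x\kappa_i\kappa_j^{-1}x^{-1}\in G_{xv}(m)$.
\end{proof}

\begin{prop}\label{small}
Let $i\ne j$, and let $u\ge1$ be an integer. If $M\ge4u+16$ and $L\ge35A(H+u)$, then every $(\{i,j\},M)$-class has density less than $2^{-u}$ in $\Sigma_L$.
\end{prop}

Proposition~\ref{small} is proved in section~\ref{sec:small}.

\subsection{The main induction}
\begin{proof}[Proof of Theorem~\ref{tree}]
For $1\le j\le k$ put
$$m_j=(22k^2p)^{j-1}H,\qquad\eps_j=(2p^{k+1})^{j-k},$$
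and let $L_0=35Am_k$. Consider the following statement.
\begin{quote}
$(S_j)$\quad There are $L\ge L_0$, a set $\EE\subset\Sigma_L$ of density at least $\eps_j$, and a nonzero $c\in\F_p^k$ with at most $j$ nonzero entries, such that $\sum c_if_i$ vanishes on $\Sigma_{m_j}(e)$ for every $e\in\EE$.
\end{quote}
If the theorem fails, then $(S_k)$ holds with $\EE=\Sigma_{L_0}$, since $L_0+m_k\le n$. On the other hand $(S_1)$ contradicts (\ref{H2}). So it is enough to prove that $(S_j)$ implies $(S_{j-1})$ for $2\le j\le k$.

Let $I$ be the support of $c$. We may assume $|I|=j$, since otherwise $(S_{j-1})$ already holds. Fix distinct $i_0,i_1\in I$, and put
$$m=m_{j-1}+1,\qquad Q=(2^Hp^{3m})^k,\qquad u=5k^2p\,m_{j-1}.$$
Using $k\ge2$, $p\ge3$ and $H\le m_{j-1}$, we have
$$\log_2(2Q/\eps_j)\le1+km_{j-1}+6kp\,m_{j-1}+k+k^2p\le u.$$
Also $m_j\ge4u+16$ and $m_k\ge H+u$. Thus Proposition~\ref{small} applies in $\Sigma_L$ with $M=m_j$.

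Call $e\in\EE$ \emph{typical} if its $(I,m)$-class meets $\EE$ in a set of density at least $\eps_j/2Q$. By Lemma~\ref{few}, the typical edges have density at least $\eps_j/2$. Let $e$ be typical. Since $\eps_j/2Q\ge2^{-u}$, some $e'\in\EE$ is $(I,m)$-equivalent to $e$ but not $(\{i_0,i_1\},m_j)$-equivalent to it. If the elements $\gamma_i$ realize the first equivalence, then
$$m\le r:=\min_{i\in I}\dep_e(\gamma_i^{-1}\gamma_{i_0})<m_j.$$
As $r+1\le m_j$, Lemma~\ref{shorten} applies. It gives a successor $e^+$ of $e$ and a nonzero vector $c'=(\tau_ic_i)$, supported in $I\setminus\{i_0\}$, such that $\sum c_i'f_i$ vanishes on $\Sigma_{r-1}(e^+)$. Since $r-1\ge m_{j-1}$, this sum vanishes on $\Sigma_{m_{j-1}}(e^+)$.

Distinct edges $e$ give distinct edges $e^+$, and there are at most $p^k$ choices of $c'$. So one $c'$ serves for a set of edges $e^+$ of density at least $\eps_j/(2p^{k+1})=\eps_{j-1}$ in $\Sigma_{L+1}$. This is $(S_{j-1})$.
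\end{proof}

\section{Equivalence classes are small}\label{sec:small}

\begin{proof}[Proof of Proposition~\ref{small}]
Let $C$ be a class. Put
$$\eps=2^{-u-1},\qquad t=H+2u+5,\qquad s=L-t.$$
Since $t+H\le5(H+u)$, we have $s\ge6A(t+H)$. Call $e\in\Sigma_t$ \emph{heavy} if $C$ has density at least $\eps$ in $\Sigma_s(e)$. We claim that each $\Gamma_i$-orbit contains fewer than $J=2/\eps$ heavy edges.

Given the claim, the heavy edges have density less than
$$J\,2^H(p+1)p^{-t}\le2^{u+2+H+2-t}=\eps$$
in $\Sigma_t$. Then $C$ has density less than $2\eps=2^{-u}$ in $\Sigma_L$, as required.

Suppose instead that $\gamma_1e_0,\dots,\gamma_Je_0$ are distinct heavy edges, for some edge $e_0$ and some $\gamma_l\in\Gamma_i$. Each set $C_l=\gamma_l^{-1}C\cap\Sigma_s(e_0)$ has density at least $\eps$, so the sum $S$ of their densities is at least $J\eps=2$. By Cauchy--Schwarz, the densities of the sets $C_l\cap C_{l'}$, over ordered pairs $l\ne l'$, sum to at least $S^2-S\ge J^2\eps^2/2$. So one of them is at least $\eps^2/2$. For this pair put $e=\gamma_le_0$ and $\gamma=\gamma_{l'}\gamma_l^{-1}\ne1$. Then $e,\gamma e\in\Sigma_t$, and the set
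$$W=\{x\in\Sigma_s(e):x\in C,\ \gamma x\in C\}$$
has density at least $\eps^2/2=2^{-2u-3}$.

For any edge $x$ define
$$d(x)=\max_{\gamma'\in\Gamma_j}\dep_x(\gamma^{-1}\gamma').$$
By (\ref{H3}) we have $d(e)\le A(t+H)$, and in particular $\gamma\notin\Gamma_j$. If $x\in W$, then $x$ and $\gamma x$ are equivalent. Since $\gamma$ is the only element of $\Gamma_i$ sending $x$ to $\gamma x$, it follows that $d(x)\ge M$.

An element $\gamma'$ contributes a positive depth at $x$ only if it agrees with $\gamma$ on the head of $x$. Since $\Gamma_j$ acts freely, at most one $\gamma'$ does so. If $d(x)\ge1$, this $\gamma'$ also agrees with $\gamma$ on the successors of $x$, so it computes $d$ there too. Lemma~\ref{drift} therefore gives, whether or not $d(x)=0$,
$$\frac1p\sum_{x'\in\Sigma_1(x)}2^{d(x')/2}\le\rho\,2^{d(x)/2}+\sqrt2.$$
Iterating, the mean of $2^{d/2}$ over $\Sigma_s(e)$ is at most
$$\rho^s\,2^{A(t+H)/2}+\frac{\sqrt2}{1-\rho}<1+25,$$
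because $\rho^6=(8/9)^3<2^{-1/2}$. But $W$ alone contributes at least $2^{-2u-3}2^{M/2}\ge32$ to this mean. This contradiction proves the claim.
\end{proof}

\section{The lattices attached to Gross points}\label{sec:lattices}

We return to the setting of Theorem~\ref{ent}. We will apply Theorem~\ref{tree} with
$$e_*=e_1,\qquad H_0=\lceil\log_2(ND)\rceil,\qquad H=50H_0,\qquad A=4w.$$
Note that $ND\ge6$ and $w\ge4$.

\subsection{The genus subgroup}
For each prime $q\mid D$, let $\pi_q$ be a uniformizer of $K_q$, viewed as an idele. Its square is trivial in $\GG$. For a set $S$ of such primes put $\pi_S=\prod_{q\in S}\pi_q$. These classes form a subgroup $\Delta_0\subset\Delta$, and they are distinct. Indeed, suppose $\pi_S\in z\,\wh\Q^\times\wh\OO^{(p)\times}$ with $z\in K^\times$. The component at $p$ shows that $z\in\Q$. The valuations at the ramified primes then show that $S$ is empty.

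Let $R'\subset R$ be the Eichler order with $R'_q=R_q\cap\pi_qR_q\pi_q^{-1}$ for $q\mid D$, and $R'_q=R_q$ otherwise. Its level is $N^+\prod_{q\mid D}q$. The function
$$\varphi'(x)=\sum_S\chi(\pi_S)\varphi(x\pi_S)$$
is defined on $X'=B^\times\backslash\wh B^\times/\wh R'^\times$ and satisfies $T_p\varphi'=a\varphi'$.

\begin{lemma}\label{nonconst}
The function $\varphi'$ is nonconstant.
\end{lemma}

\begin{proof}
We pass from $\varphi$ to $\varphi'$ one prime $q\mid D$ at a time, replacing a function $\psi$ by $\psi+\chi(\pi_q)\psi(\,\cdot\,\pi_q)$. Here $\psi$ is invariant under the adelic units of an Eichler order equal to $R_q$ at $q$. Suppose the new function is constant. Then $\psi$ is invariant under both $R_q^\times$ and $\pi_q^{-1}R_q^\times\pi_q$. These are the unit groups of adjacent maximal orders, so $\psi$ is invariant under $\mathrm{SL}_2(\Q_q)$. By strong approximation, $\psi$ factors through the reduced norm. Hence it factors through the trivial group $\Q_{>0}\backslash\wh\Q^\times/\wh\Z^\times$, and is constant.
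\end{proof}

The stabilizer of each point of $X'$, taken modulo $\pm1$, has order at most $12$. Eichler's mass formula therefore gives
\begin{equation}\label{mass}
|X'|\le(ND)^2.
\end{equation}

\subsection{The functions and the lattices}
Choose ideles $\sigma_i=(x_i,y_i)$, for $1\le i\le k$, representing $\Delta/\Delta_0$. Then $k\le w/2$. By Minkowski's bound, after multiplying by elements of $K^\times$ we may assume that $\sigma_i$ generates an integral ideal $\mathfrak a_i$ of norm $n_i\le\sqrt D$. Define
$$f_i(u\to v)=\chi(\sigma_i)\big(a\varphi'(x_i,y_iv)-\varphi'(x_i,y_iu)\big).$$
Each $f_i$ is $a$-harmonic, since $T_p\varphi'=a\varphi'$ and $p=0$ in $\F$. Moreover
\begin{equation}\label{sum}
\sum_{i=1}^kf_i(u\to v)=\sum_{\delta\in\Delta}\chi(\delta)\big(a\varphi(\delta\cdot v)-\varphi(\delta\cdot u)\big).
\end{equation}

Let $U$ be the unit group of $(\Z+4R')\otimes\wh\Z^{(p)}$. It has index at most $4^4$ in $\wh R'^{(p)\times}$. Put $\Lambda_i=B^\times\cap x_iUx_i^{-1}$, the intersection being taken in $\wh B^{(p)\times}$. This group contains $-1$ and $p$, and its reduced norms lie in $p^\Z$. Let $\Gamma_i$ be the image of $y_i^{-1}\Lambda_iy_i$ in $G$. Then $f_i$ is $\Gamma_i$-invariant.

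\begin{lemma}\label{check1}
Condition (\ref{H1}) of Theorem~\ref{tree} holds.
\end{lemma}

\begin{proof}
Suppose $b\in\Lambda_i$ fixes a vertex. After division by a power of $p$, it has reduced norm $1$ and integral trace. As $B$ is definite, $|\trd b|\le2$. At the prime $2$, it is conjugate to an element of $\Z_2+4R'_2$, so $16$ divides $(\trd b)^2-4$. Hence $b=\pm1$, and $\Gamma_i$ acts freely.

The map $v\mapsto(x_i,y_iv)$ embeds the set of $\Gamma_i$-orbits in $B^\times\backslash\wh B^\times/UR_p^\times$. By \eqref{mass}, this set has at most $4^4(ND)^2\le2^H$ elements.
\end{proof}

\begin{lemma}\label{check2}
Condition (\ref{H2}) of Theorem~\ref{tree} holds.
\end{lemma}

\begin{proof}
On real functions, $T_p/(p+1)$ defines a reversible Markov chain on $X'$. By \eqref{mass}, each point has stationary probability at least $1/(12(ND)^2)$. By the Jacquet--Langlands correspondence and the Ramanujan bound in weight two, the eigenvalues on the complement of the constants have absolute value at most $2\sqrt p/(p+1)\le\sqrt3/2$. Since
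$$(\sqrt3/2)^{20H_0}<2^{-4H_0}<1/(12(ND)^2),$$
any two points of $X'$ are joined by a walk of length exactly $20H_0$.

Suppose $f_i$ vanishes on $\Sigma_H(e)$, and put $\psi(v)=\varphi'(x_i,y_iv)$. Then there is a $z\in\F$ such that $\psi=za^{-j}$ on the heads of $\Sigma_j(e)$, for all $0\le j\le H$. These heads include the ball of radius $20H_0+1$ about the head $v$ of any edge in $\Sigma_{20H_0+1}(e)$. The endpoints of the walks of length $20H_0$ from $v$ cover $X'$.

If $z=0$ or $a^2=1$, then $\psi$ takes the same value at all these endpoints, contrary to Lemma~\ref{nonconst}. Otherwise $\varphi'$ is nowhere zero and $a\ne a^{-1}$. From every point of $X'$, one step of the chain then multiplies $\varphi'$ by $a$ with probability $1/(p+1)$, and by $a^{-1}$ with probability $p/(p+1)$. Reversibility forces these two probabilities to be equal, a contradiction.
\end{proof}

\section{The Diophantine estimate}\label{sec:dioph}

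It remains to bound how closely an element of $\Gamma_i$ can approach $\Gamma_j$. We use that $\sigma_j/\sigma_i$ has finite order in $\GG$ but does not lie in $\Delta_0$.

\begin{lemma}\label{irrational}
For $i\ne j$ put $y=y_j/y_i$ and $\omega=\bar y/y\in K_p^\times$. Then $\omega\notin K$. However, $\omega^m=\bar z/z$ for some integer $1\le m\le w$ and some nonzero $z\in\OO$ with $|z|\le D^{w/2}$.
\end{lemma}

\begin{proof}
Let $m$ be the order of $\sigma=\sigma_j/\sigma_i$ in $\GG$. Then $\sigma^m\in z_0\wh\Z^\times\wh\OO^{(p)\times}$ for a generator $z_0\in K^\times$ of $(\mathfrak a_j/\mathfrak a_i)^m$. The component at $p$ gives $\omega^m=\bar z_0/z_0$. The element $z=n_i^mz_0$ generates $(\mathfrak a_j\bar{\mathfrak a}_i)^m$, so it has the required properties.

Suppose $\omega\in K$. By Hilbert's Theorem 90, $y\in K^\times\Q_p^\times$. So the class of $\sigma$ has a representative $\sigma'$ whose component at $p$ is $1$. Write $\sigma'^m\in z_1\wh\Z^\times\wh\OO^{(p)\times}$ with $z_1\in K^\times$. The component at $p$ shows that $z_1\in\Q$. Hence the ideal of $\sigma'$ is invariant under conjugation, and is a rational multiple of a product of ramified primes. Thus $\sigma'\in\pi_S\wh\Q^\times\wh\OO^{(p)\times}$ for some $S$. This contradicts $\sigma\notin\Delta_0$.
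\end{proof}

\begin{lemma}\label{check3}
Condition (\ref{H3}) of Theorem~\ref{tree} holds.
\end{lemma}

\begin{proof}
Take $i,j,\gamma,\gamma',e,t$ as in that condition. Let $v$ be the head of $e$ and put $s=t+1$. Both $v$ and $\gamma v$ are at distance $s$ from $v_0$. Suppose that $\gamma^{-1}\gamma'\in G_v(r)$ for an integer $r>s$. We must show that $r\le4w(t+H)$.

\emph{Step 1: lifting.} Lift $\gamma$ and $\gamma'$ to $\beta=y_i^{-1}by_i$ and $\beta'=y_j^{-1}b'y_j$, with $b\in\Lambda_i$ and $b'\in\Lambda_j$. Both move $v$ by an even distance, so we may scale by powers of $p$ to get $\nrd b=\nrd b'=1$. Both move $v_0$ by at most $2s$, so
$$\beta,\beta'\in p^{-s}R_p.$$
If $v=[\LL]$, then $\beta^{-1}\beta'$ has determinant $1$ and is scalar modulo $p^r\End(\LL)$. As $p$ is odd, the scalar is $\pm1$, and we may make it $1$ by changing the sign of $b'$. Since $\End(\LL)\subset p^{-s}R_p$, we get
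$$\beta'-\beta\in p^{r-2s}R_p.$$

\emph{Step 2: projecting away from $K$.} Put $\iota=\sqrt{-D}\in\OO$. For $x\in B_p$, let $x_-=\frac12(x-\iota x\iota^{-1})$ be its component orthogonal to $K_p$. This projection preserves $R_p$, because $p\nmid2D$. Also $x_-y=\bar yx_-$ for all $y\in K_p$, so
$$\beta_-=(\bar y_i/y_i)\,b_-,\qquad\beta'_-=(\bar y_j/y_j)\,b'_-.$$

We claim that $b_-\ne0$. Otherwise $\beta\in K_p^\times$. The map $[\LL]\mapsto[\OO_p\LL]$ commutes with $K_p^\times$, and by \eqref{orbit} it sends both $v$ and $\gamma v$ to $v_0$. So $\gamma$ fixes $v_0$, contrary to Lemma~\ref{check1}.

\emph{Step 3: clearing denominators.} Both $\sigma_i$ and $n_i\sigma_i^{-1}$ lie in $\wh\OO\subset\wh R$. Therefore $n_ip^sb\in R$, and similarly $n_jp^sb'\in R$. Put $Z=2Dn_in_jp^s\le2D^2p^s$. Then $Zb_-$ and $Zb'_-$ lie in $R$. Their reduced norms are at most $Z^2$, since $B$ is definite. Hence
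$$Z_1=Z^2\nrd(b_-)\in\Z,\qquad Z_2=Z^2\,b'_-\overline{b_-}\in R\cap K=\OO$$
satisfy $1\le Z_1\le Z^2$ and $|Z_2|\le Z^2$. With $\omega$ as in Lemma~\ref{irrational}, Steps 1 and 2 give
\begin{equation}\label{approx}
\omega Z_2-Z_1=Z^2(\beta'_--\beta_-)\overline{\beta_-}\in p^{r-s}R_p\cap K_p=p^{r-s}\OO_p.
\end{equation}

\emph{Step 4: Liouville's argument.} With $m$ and $z$ as in Lemma~\ref{irrational}, we deduce that
$$\bar zZ_2^m-zZ_1^m=z\big((\omega Z_2)^m-Z_1^m\big)\in p^{r-s}\OO.$$
Suppose that $p^{r-s}>2D^{w/2}Z^{2w}$. Then this element is zero, so $\omega Z_2/Z_1$ is a root of unity. By \eqref{approx} and $Z_1<p^{r-s}$, it lies in the torsion-free group $1+p\OO_p$. So $\omega=Z_1/Z_2\in K$, contrary to Lemma~\ref{irrational}. Therefore
$$r\le s+\log_p(2D^{w/2})+2w\log_pZ.$$
Each of $s$ and $\log_pZ$ is at most $t+H$, and $\log_p(2D^{w/2})\le wH$. Thus $r\le4w(t+H)$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{ent}]
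By Lemmas~\ref{check1}, \ref{check2} and~\ref{check3}, Theorem~\ref{tree} applies. So $\sum f_i$ is nonzero somewhere on $\Sigma_n(e_1)$, where
$$n=7200\,wH_0\,(22k^2p)^{k-1}.$$
By \eqref{orbit} and \eqref{sum}, this is the required nonvanishing.

For the bound, recall that $k\le w/2$, $p<w$ and $w\ge4$. Thus $22k^2p\le w^5$. Also $H_0\le2\log_2(ND)$ and $14400\le w^7$. Therefore
$$\log_2(2wp^{n+1})\le(n+3)\log_2w\le nw\le w^{5w/2+4}\log_2(ND)\le w^{4w}\log_2(ND).\qedhere$$
\end{proof}

\end{document}
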